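\documentclass[12pt,a4paper,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\Z}{\mathbb Z}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\QZ}{\mathbb Q/\mathbb Z}
\newcommand{\br}{\mathbf r}
\newcommand{\bff}{\mathbf f}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\cone}{cone}

\begin{document}
\title[The exponent of the Schur multiplier]
{Symmetric ideals, surfaces and the exponent of the Schur multiplier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a finite group $G=F/R$, the torsion subgroup of the quotient
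$\br/(\br\bff+\bff\br)$ of ideals in the free group ring is the Schur
multiplier of $G$. Homotopical methods are used to show that its exponent
admits no linear bound in terms of the exponent of $G$. For every odd prime
$p$ and every $s\geq1$ there is a finite group of exponent $p^s$ whose
multiplier contains an element of order $p^{\lfloor 3s/2\rfloor}$; for $p=2$
the order is $2^{\lfloor(3s-1)/2\rfloor}$. Thus Schur's exponent conjecture,
and its proposed weakening by a factor $p$, fail at every prime. Similar
examples are given for the Bogomolov multiplier.
\end{abstract}

\maketitle

\section{Introduction}

Our aim is to apply homotopy theory to the oldest question about symmetric
products of ideals in a free group ring, the question of the exponent of the
Schur multiplier.

Let $F$ be a free group and $\bff$ the augmentation ideal of $\Z[F]$. For
normal subgroups $R_i$ of $F$ put $\br_i=(R_i-1)\Z[F]$. Mikhailov, Passi and
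Wu \cite{MPW} asked for the structure of the quotients
$$
Q(\br_1,\dots,\br_n)=\frac{\br_1\cap\dots\cap\br_n}
{\sum_{\sigma}\br_{\sigma(1)}\cdots\br_{\sigma(n)}},
$$
where $\sigma$ runs over all permutations, and related them to homotopy and
homology groups of loop spaces. The first case is already classical. By
\cite[Proposition 2.1]{MPW} one has $Q(\br,\bff)\cong R/[R,F]$. Hence, if
$G=F/R$ is finite, the torsion subgroup of $Q(\br,\bff)$ is the Schur
multiplier
$$
H_2(G)=\frac{R\cap[F,F]}{[R,F]}.
$$
It is killed by the order of $G$, and one would like to know to what extent it
is controlled by the exponent of $G$. For a finite $p$-group $G$ there are two
well-known questions.
\begin{quote}
(1) Does $\exp H_2(G)$ divide $\exp G$?

\noindent
(2) Does $\exp H_2(G)$ divide $p\cdot\exp G$?
\end{quote}

The affirmative answer to (1) is usually called Schur's exponent conjecture.
It holds, for instance, for powerful groups \cite{LM} and, when $p$ is odd,
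for groups of class at most $p$ \cite{AKT}. Bayes, Kautsky and Wamsley
\cite{BKW} found a group of exponent $4$ with multiplier of exponent $8$.
Almost fifty years later Vaughan-Lee \cite{VL} found groups of exponents $5$
and $9$ with multipliers of exponents $25$ and $27$. These examples come from
machine computation. As far as we know, no counterexample has been found for a
prime $p>5$, and none in which the ratio of the two exponents exceeds $p$. The
affirmative answer to (2) was conjectured by Thomas \cite{Th}. In the other
direction, Moravec \cite{Mor1} deduced from the solution of the restricted
Burnside problem that $\exp H_2(G)$ is bounded by some function of $\exp G$,
and he has conjectured the bound $(\exp G)^2$ (see \cite{VL}). For bounds that
involve further invariants of $G$, see \cite{Sam}, \cite{XZ}.

We show that both questions have a negative answer at every prime, and that no
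constant can replace the factor $p$ in (2). Put
\begin{equation}\label{eps}
e(p,s)=\begin{cases}\lfloor 3s/2\rfloor,& p\text{ odd},\\
\lfloor(3s-1)/2\rfloor,& p=2.\end{cases}
\end{equation}
For every $p$ and every $s\geq1$ we construct a finite group $G$ with
$$
\exp G=p^s,\qquad \Z/p^{e(p,s)}\subseteq H_2(G).
$$
The construction also applies to the Bogomolov multiplier
$B_0(G)\subseteq H^2(G;\QZ)$, which consists of the classes that vanish on all
abelian subgroups \cite{Bog}. Its exponent is known to divide $\exp G$ for
several classes of groups \cite{Mor2}. We show that it too admits no linear
bound.

The idea is to map a closed surface to $BG$, and to follow its fundamental
class up a tower of extensions whose kernels have exponent $p$. The obvious
extension allows one to divide a cohomology class by $p$. We prove that a
class from $B_0(G)$ can be divided by $p^2$. The obstruction to the second
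division is studied on the $p$-fold join of the covering surface, with its
cyclic symmetry. After enough handles have been added to the surface, Smith
theory detects the obstruction on the fixed points of this symmetry, and there
it is given by commuting pairs of elements of $G$. The class obtained need not
lie in $B_0$, but the obvious extension brings it back there. Recording the
exponent of the group and the order of the class, we thus get a cycle
$$
(q,N)\ \longrightarrow\ (pq,\,p^2N)\ \longrightarrow\ (p^2q,\,p^3N)
$$
that can be repeated indefinitely. That $p$th powers of relation modules carry
higher homology of $G$ is familiar from work on torsion in free central
extensions (see \cite{St}). Smith theory \cite{Borel} and Steenrod's power
construction \cite{SE} are used in their standard forms.

Section 2 collects the technical results. The main results are Theorems
\ref{main} and \ref{mainB}, proved in Section 3.

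\section{Technical results}

Fix a prime $p$. Cohomology has coefficients in $\Fp$ unless others are shown,
and $\Fp$ is identified with the subgroup of order $p$ of $\QZ$. We write
$\delta$ for the connecting homomorphism of the coefficient sequence
$0\to\Fp\to\QZ\xrightarrow{p}\QZ\to0$.

Let $X$ be a closed oriented surface of positive genus, with its standard cell
structure. Then $\pi=\pi_1(X)=F/\langle w\rangle^F$, where $F$ is free on the
letters $a_i,b_i$ and $w=\prod_i[a_i,b_i]$. Put
$$
\wt\pi=F/[\langle w\rangle^F,F],
$$
and let $z\in\wt\pi$ be the image of $w$. This is the fundamental group of the
circle bundle over $X$ with Euler number $\pm1$, and the central element $z$
is the class of the fibre. For a subgroup $L$ of $\pi$, let $\wt L$ be its
preimage in $\wt\pi$.

A \emph{marking} of a finite $p$-group $G$ is an epimorphism $\pi\to G$ under
which the fundamental class $[X]$ has non-zero image in $H_2(G;\Fp)$. We
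denote its kernel by $R$. A \emph{character} of the marked group is a
homomorphism $\chi\colon\wt R\to\QZ$ that is invariant under conjugation by
$\wt\pi$. The \emph{level} of $\chi$ is the order of $\chi(z)$.

By Hopf's formula, $w$ defines an element of $H_2(G)$, and $\chi$ defines a
homomorphism $H_2(G)\to\QZ$ that sends it to $\chi(z)$. So the level is a
power of $p$, and
\begin{equation}\label{level}
\text{if $\chi$ has level $N$, then $H_2(G)$ contains an element of order $N$.}
\end{equation}
Up to sign, this homomorphism is the class
$$
\alpha=[\chi\circ\varepsilon]\in H^2(G;\QZ),
$$
where $\varepsilon\in Z^2(G;\wt R_{ab})$ is a cocycle of the extension
$\wt\pi/[\wt R,\wt R]$ of $G$. We call $\chi$ \emph{unramified} if
$$
\chi([a,b])=0\quad\text{whenever } a,b\in\wt\pi \text{ and } [a,b]\in\wt R.
$$
This says that $\alpha$ vanishes on every torus mapped to $BG$, that is,
$\alpha\in B_0(G)$.

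\begin{lemma}\label{root}
Let $L\leq\pi$ have finite index $d$, and let $\varphi\colon\wt L\to\QZ$ be a
homomorphism. Suppose that $m\geq1$ and $\zeta\in\QZ$ satisfy
$m\zeta=\varphi(z)$ and $d\zeta=0$. Then there is a homomorphism
$\psi\colon\wt L\to\QZ$ with $m\psi=\varphi$ and $\psi(z)=\zeta$.
\end{lemma}

\begin{proof}
The group $\wt L$ is the fundamental group of a circle bundle with Euler
number $\pm d$ over a closed oriented surface. Hence $\wt L_{ab}$ is the
direct sum of a free abelian group and a cyclic group of order $d$ generated
by $z$. Define $\psi$ on the two summands separately.
\end{proof}

Let $S\to X$ be the covering with $\pi_1(S)=R$. Suppose that $\chi$ is a
character and $\psi\colon\wt R\to\QZ$ is a homomorphism with $p\psi=\chi$. For
$g\in G$ the homomorphism
\begin{equation}\label{defx}
x(g)=g\psi-\psi
\end{equation}
is killed by $p$ and vanishes on $z$. Thus $x$ is a $1$-cocycle of $G$ with
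values in $\Hom(R,\Fp)=H^1(S)$.

\begin{lemma}\label{dtwo}
The differential $d_2\colon H^1(G;H^1(S))\to H^3(G)$ in the spectral sequence
of $R\to\pi\to G$ sends $[x]$ to $\pm\delta\alpha$.
\end{lemma}

\begin{proof}
Regard $\psi$ as a $0$-cochain of $G$ with values in $\Hom(\wt R_{ab},\QZ)$.
The $2$-cochain $\psi\cup\varepsilon$, multiplied by $p$, represents $\alpha$.
Its coboundary $x\cup\varepsilon$ therefore represents $\delta\alpha$. Since
$x$ vanishes on $z$, we may replace $\varepsilon$ here by its image in
$Z^2(G;R_{ab})$, a cocycle of the extension $\pi/[R,R]$. The cup product with
the class of this extension is $\pm d_2$ \cite{HS}.
\end{proof}

We shall repeatedly \emph{stabilize} a marking. Let $X_n$ be obtained from
$X=X_0$ by adding $n$ handles, with standard generators $v_i,v_i'$. Write
$\pi_{(n)}$ for its fundamental group, and put
$$
G_n=G\times V_n,\qquad V_n=(\Z/p)^n.
$$
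Map $\pi_{(n)}$ onto $G_n$ by sending the old generators to $G$ as before, the
$v_i$ to the basis of $V_n$, and the $v_i'$ to $1$. Let $R_n$ be the kernel
and $S_n\to X_n$ the corresponding covering. Pinching the last handle gives a
cellular map $X_{n+1}\to X_n$ of degree one. It lifts to a map
$$
S_{n+1}\longrightarrow S_n\quad\text{of degree } p,
$$
equivariant with respect to the projection $G_{n+1}\to G_n$. Each $G_n$ is
marked, and $\exp G_n=\exp G$. A character of $G$ pulls back to a character of
$G_n$ of the same level, and an unramified character remains unramified. We
use the same letter for an object and its pull-backs. Put
$$
U_n=H_1(S_n;\Fp),\qquad M_n=H^1(S_n)=U_n^*.
$$
The index $\infty$ will denote the direct limit of cohomology groups over $n$.
For example, $M_\infty=\varinjlim M_n$ and
$H^i(G_\infty;M_\infty)=\varinjlim H^i(G_n;M_n)$. By the statements about
degrees,
\begin{equation}\label{van}
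H^2(X_\infty)=\Fp,\qquad H^2(S_\infty)=0.
\end{equation}

\begin{lemma}\label{powers}
Let $Y_{j,n}=(S_n)^j/G_n$, where the action is diagonal. If $j\geq2$, then
$H^i(Y_{j,\infty})=0$ for all $i>j$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{coinv}
\varinjlim\,(M_n^{\otimes k})_{G_n}=0\qquad(k\geq1).
\end{equation}
Let $h_1,\dots,h_k\in M_m$, and let $B$ be the group of order $p$ generated by
the image of $v_{m+1}$. It acts freely on $S_n$ for $n>m$, and it fixes every
cochain pulled back from $S_m$. Let $A^*$ be the direct limit of the cellular
cochain complexes of the $S_n$. Each $A^i$ is a direct limit of free
$\Fp[B]$-modules, so it is flat, and hence free. By \eqref{van} the map
$A^1\to A^2$ is onto. Its kernel, the module of $1$-cocycles, is therefore
free too, and its $B$-invariant elements are norms. Consequently
$h_1=\sum_{b\in B}bh$ for some $h\in M_\infty$, and
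$$
h_1\otimes\dots\otimes h_k=\sum_{b\in B}b(h\otimes h_2\otimes\dots\otimes h_k).
$$
The right-hand side vanishes in the coinvariants, which proves \eqref{coinv}.

Now take the direct limit of the Serre spectral sequences of the bundles
$(S_n)^{j-1}\to Y_{j,n}\to X_n$. Its second page is
$$
E_2^{a,b}=\varinjlim H^a\bigl(X_n;H^b((S_n)^{j-1})\bigr).
$$
This vanishes for $a>2$. By \eqref{van} and the K\"unneth formula it also
vanishes for $b>j-1$, and for $b=j-1$ the coefficients may be replaced by
$M_n^{\otimes(j-1)}$. Poincar\'e duality identifies $H^2(X_n;-)$ with the
coinvariants, compatibly with the pinch maps since these have degree one.
Hence $E_2^{2,j-1}=0$ by \eqref{coinv}, and $E_2^{a,b}=0$ whenever $a+b>j$.
\end{proof}

The next lemma is a form of the Magnus embedding.

\begin{lemma}\label{magnus}
Let $n\geq m+p-1$, let $r\mapsto\bar r$ be the natural map $R_n\to U_m$, and
put $D=R_n^p\gamma_p(R_n)$. There is a $\pi_{(n)}$-equivariant homomorphism
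$\mu\colon D\to U_m^{\otimes p}$ such that
$$
\mu(r^p)=\bar r^{\otimes p},\qquad
\mu([r_1,\dots,r_p])=[\bar r_1,\dots,\bar r_p],
$$
where the last bracket is the Lie bracket of the tensor algebra.
\end{lemma}

\begin{proof}
Consider the group $1+U_m+\dots+U_m^{\otimes p}$ of units in the tensor
algebra truncated above degree $p$. It is obtained from $U_m$ by $p-1$
successive central extensions with elementary abelian kernels. The obstruction
to lifting a homomorphism defined on $R_l$ through such an extension lies in a
direct sum of copies of $H^2(S_l)$, so it vanishes on $R_{l+1}$. Hence
$r\mapsto\bar r$ lifts to a homomorphism $r\mapsto1+\bar r+\cdots$ on $R_n$.
This sends $r^p$ to $1+\bar r^{\otimes p}$, and $[r_1,\dots,r_p]$ to
$1+[\bar r_1,\dots,\bar r_p]$. As these elements generate $D$, the restriction
to $D$ has the form $1+\mu$, and the formulas show that $\mu$ is equivariant.
\end{proof}

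Finally we recall Steenrod's construction. Let $C=\langle\sigma\rangle$ be
cyclic of order $p$, acting on $p$th tensor powers by cyclic permutation. Let
$\xi\in H^1(C)$ be a generator, and let $\tau\in H^2(C)$ be the Euler class of
a faithful complex character. The classes $\tau^i$ and $\xi\tau^i$ form a
basis of $H^*(C)$, also for $p=2$.

Let $U$ be a finite $\Fp[G]$-module. A class $y\in H^2(G;U)$ is a morphism
$\Fp\to U[2]$ in the derived category. Its $p$th tensor power is a class
$$
P(y)\in H^{2p}(G\times C;U^{\otimes p}),
$$
natural in $U$, with $P(0)=0$. Put $M=U^*$ and $T=M^{\otimes p}$. The map
$u\mapsto u^{\otimes p}$ from $U$ to the coinvariants $(U^{\otimes p})_C$ is
linear. We denote its dual by
$$
\nu\colon T^C\to M,\qquad \langle\nu(t),u\rangle=\langle t,u^{\otimes p}\rangle .
$$
All cup products below are formed with the evaluation pairings.

\begin{lemma}\label{steenrod}
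Let $b\in H^1(G\times C;T)$ and $o\in H^3(G)$ satisfy
$b\cup P(y)=o\times\tau^{p-1}$, and suppose that $b$ restricts to zero on $G$.
Then there is $c\in T$ such that $gc-c\in T^C$ for all $g\in G$ and
$$
[\,g\mapsto\nu(gc-c)\,]\cup y=o.
$$
\end{lemma}

\begin{proof}
Let $W$ be the periodic resolution for $C$, with generators $e_i$, and let
$N_*$ denote normalized chains. The class $P(y)$ is represented by
$y^{\otimes p}\circ\Phi$, where
$$
\Phi\colon W\otimes N_*(EG)\to N_*(EG)^{\otimes p}
$$
is an equivariant diagonal that is natural for all simplicial sets. Let
$\Delta$ be a simplex of dimension $q$. By naturality, the component of
$\Phi(e_{2p-q}\otimes\Delta)$ in $N_2(EG)^{\otimes p}$ is zero if $q<2$, and
is $\kappa\,\Delta^{\otimes p}$ if $q=2$, for a universal constant
$\kappa\in\Fp$. This constant is non-zero: it is the one that normalizes the
Steenrod operation $P^0$ (or $Sq^0$) to be the identity
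\cite[Chapter VII]{SE}. Thus, after we project the coefficients to
$(U^{\otimes p})_C$, the K\"unneth decomposition of $P(y)$ has the form
\begin{equation}\label{pzero}
P(y)=\kappa\,y^{(p)}\times\tau^{p-1}+(\text{terms of degree}>2\text{ in }G),
\end{equation}
where $y^{(p)}$ is the image of $y$ under $u\mapsto u^{\otimes p}$, and
$\kappa\ne0$.

The map $h\mapsto\xi\cup h^{\otimes p}$ is a $G$-isomorphism $M\to H^1(C;T)$.
So the restriction of $b$ to $C$ is $\xi\cup h^{\otimes p}$ with $h\in M^G$.
By the inflation--restriction sequence,
$$
b=b'+\xi\cup h^{\otimes p},
$$
where $b'$ is inflated from a class $b'\in H^1(G;T^C)$. Therefore
$$
o\times\tau^{p-1}=b'\cup P(y)+\xi\cup P(h\cup y).
$$
By \eqref{pzero}, all terms of $b'\cup P(y)$ have degree at least $3$ in $G$.
By \eqref{pzero} for the trivial module, the term of degree $2$ in $G$ on the
right is $\kappa\,(h\cup y)\times\xi\tau^{p-1}$. Hence $h\cup y=0$, and the
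second summand vanishes altogether. Comparing the terms of degree $3$ in $G$
now gives $o=\pm\kappa\,\nu_*(b')\cup y$.

The image of $b'$ in $H^1(G;T)$ is the restriction of $b$ to $G$, which is
zero. So $b'$ is represented by a cocycle $g\mapsto gc-c$ with $c\in T$ and
with values in $T^C$. It remains to multiply $c$ by $\pm\kappa$.
\end{proof}

\section{Constructions}

\subsection{The join construction}
A $p$th root $\psi$ of a character is in general not invariant. We show that,
for an unramified character, its failure to be invariant is matched by that of
a tensor of degree $p$.

\begin{prop}\label{tensor}
Let $\chi$ be an unramified character of a marked group $G$. Let
$\psi\colon\wt R\to\QZ$ be a homomorphism with $p\psi=\chi$, and let $x$ be
the cocycle \eqref{defx}. Then for some $m$ there is a tensor
$c\in M_m^{\otimes p}$ such that, for all $g\in G_m$ and $u\in U_m$,
\begin{quote}
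$(i)$ $gc-c$ is invariant under all permutations of the $p$ factors;

\noindent
$(ii)$ $\langle gc-c,\,u^{\otimes p}\rangle=-\langle x(g),u\rangle$.
\end{quote}
\end{prop}

\begin{proof}
Let $K_n=S_n*\dots*S_n$ be the join of $p$ copies of $S_n$. The group $G_n$
acts on it diagonally and freely, and $C$ permutes the factors. Put
$$
Z_n=K_n/G_n,\qquad T_n=M_n^{\otimes p},\qquad o=\delta\alpha\in H^3(G).
$$
Then $Z_n$ is a finite $C$-complex, and in Borel cohomology
$H^*_{G_n\times C}(K_n)=H^*_C(Z_n)$.

\smallskip
\emph{Step 1: $H^i(Z_\infty)=0$ for $i\geq2p$.}
Filter the join by the number $j$ of non-zero barycentric coordinates,
$1\leq j\leq p$. The $j$th stratum contributes to $H^i(Z_\infty)$ a direct sum
of copies of $H^{i-j+1}(Y_{j,\infty})$. For $j=1$ we have $Y_{1,n}=X_n$, so
this vanishes for $i>2$. For $j\geq2$ it vanishes for $i>2j-1$, by Lemma
\ref{powers}.

\smallskip
\emph{Step 2: multiplication by $\tau$ is injective on $H^i_C(Z_\infty)$ for
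$i\geq2p$.}
By the Gysin sequence, its kernel is the image of
$\varinjlim H^{i+1}(Z_n\times_CS^1)$. The space $Z_n\times_CS^1$ fibres over
a circle with fibre $Z_n$. By Step 1 and the Wang sequence, this limit is
zero.

\smallskip
\emph{Step 3: the image of $o$ in $H^3_C(Z_n^C)$ is zero.}
For $g\in G_n$ put $K_g=\{k\in K_n\mid \sigma k=gk\}$. This set is empty
unless $g^p=1$. If $g^p=1$, a point of $K_g$ has equal barycentric coordinates
and is determined by its first entry, which is arbitrary; so $K_g\cong S_n$.
The fixed set $Z_n^C$ is the disjoint union of the closed oriented surfaces
$$
X_g=K_g/C_{G_n}(g),
$$
one for each conjugacy class of elements with $g^p=1$. The stabilizer of $K_g$
in $G_n\times C$ is the direct product of the centralizer $C_{G_n}(g)$, which
acts freely, and the group of order $p$ generated by $(g^{-1},\sigma)$, which
acts trivially. Thus the Borel construction of this component is
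$X_g\times B(\Z/p)$. We have
$$
H_2\bigl(X_g\times B(\Z/p);\Z\bigr)=\Z\oplus\bigl(H_1(X_g;\Z)\otimes\Z/p\bigr),
$$
and the second summand is generated by tori. Since $\chi$ is unramified, the
pull-back of $\alpha$ vanishes on that summand. It is therefore divisible by
$p$, and the pull-back of $o=\delta\alpha$ is zero.

\smallskip
\emph{Step 4: the image of $o\times\tau^{p-1}$ in $H^{2p+1}_C(Z_\infty)$ is
zero.}
By Step 3, the image of $o$ in $H^3_C(Z_0)$ comes from
$H^*_C(Z_0,Z_0^C)=H^*(Z_0/C,Z_0^C)$. This group vanishes in high degrees, so
the image of $o$ is killed by a power of $\tau$. Now apply Step 2.

\smallskip
\emph{Step 5: construction of the tensor.}
The cohomology of the pair $(\cone S_n,S_n)$ is $M_n$ in degree $2$ and
$H^2(S_n)$ in degree $3$. Consider the morphisms
\begin{equation}\label{one}
M_n[-2]\longrightarrow C^*(\cone S_n,S_n)\longrightarrow C^*(\cone S_n)\simeq\Fp
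\end{equation}
in the derived category of $\Fp[G_n]$-modules, the first being given by
truncation. Their composite is a class
$y_n\in\Ext^2_{G_n}(M_n,\Fp)=H^2(G_n;U_n)$, and the cup product with $y_n$ is,
up to sign, the differential $d_2$ of the fibration $S_n\to X_n\to BG_n$. By
\eqref{van}, the first morphism in \eqref{one} induces an isomorphism on
equivariant cohomology in the limit. The sequence of the pair therefore
becomes
$$
H^2(G_\infty)\longrightarrow H^2(X_\infty)\longrightarrow
H^1(G_\infty;M_\infty)\xrightarrow{\ \cup y\ }H^3(G_\infty).
$$
The first map is onto, because $[X]$ is non-zero in $H_2(G;\Fp)$. Hence
\begin{equation}\label{inj}
\cup\,y\colon H^1(G_\infty;M_\infty)\to H^3(G_\infty)\quad\text{is injective.}
\end{equation}

The pair $(\cone K_n,K_n)$ is, equivariantly, the $p$th power of the pair
$(\cone S_n,S_n)$. So the $p$th tensor power of \eqref{one} is
$$
T_n[-2p]\longrightarrow C^*(\cone K_n,K_n)\longrightarrow\Fp,
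$$
with composite $P(y_n)$. Here $C$ acts on $T_n$ without signs, since $M_n$
lies in even degree. Again the first morphism induces an isomorphism in the
limit, and we obtain exact sequences
$$
H^1(G_\infty\times C;T_\infty)\xrightarrow{\ \cup P(y)\ }
H^{2p+1}(G_\infty\times C)\longrightarrow H^{2p+1}_C(Z_\infty),
$$
$$
H^{2p}(Z_\infty)\longrightarrow H^1(G_\infty;T_\infty)
\longrightarrow H^{2p+1}(G_\infty),
$$
where the second is obtained by forgetting the action of $C$.

By Step 4 and the first sequence, there is a class $b$ with
$b\cup P(y)=o\times\tau^{p-1}$. The class $o\times\tau^{p-1}$ restricts to
zero on $G_\infty$. By Step 1 and the second sequence, so does $b$. Both
equalities hold at some finite stage $n$. Lemma \ref{steenrod} then gives
$c_0\in T_n$ such that $gc_0-c_0\in T_n^C$ for all $g$, and
$$
[\,g\mapsto\nu(gc_0-c_0)\,]\cup y_n=o.
$$
By Lemma \ref{dtwo} we also have $[x]\cup y_n=\pm o$. Change the sign of $c_0$
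if necessary. By \eqref{inj} there are then $m\geq n$ and $h\in M_m$ with
$$
\nu(gc_0-c_0)=x(g)+gh-h\qquad(g\in G_m).
$$
Since $\nu(h^{\otimes p})=h$, the tensor $c_1=c_0-h^{\otimes p}$ satisfies
$gc_1-c_1\in T_m^C$ and $\nu(gc_1-c_1)=x(g)$.

Finally, put $c=\sum_\rho\rho c_1$, where $\rho$ runs over representatives of
the left cosets of $C$ in the symmetric group of degree $p$. Then $(i)$ holds.
The number of cosets is $(p-1)!\equiv-1\pmod p$, which gives $(ii)$.
\end{proof}

\subsection{The tower of extensions}
We can now carry out the two steps described in the introduction. Observe
that, if $D\leq R_n$ is normal of $p$-power index in $\pi_{(n)}$, then
$\pi_{(n)}\to\pi_{(n)}/D$ is again a marking, because this quotient maps onto
$G_n$.

\begin{prop}\label{gain}
Suppose that a marked group of exponent dividing $q$ has an unramified
character of level $N>1$. Then some marked group of exponent dividing $pq$ has
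a character of level $p^2N$.
\end{prop}

\begin{proof}
Let $G$ and $\chi$ be the given group and character. After stabilization we
may assume that $p^2N$ divides $|G|$. By Lemma \ref{root} there is a
homomorphism $\varphi\colon\wt R\to\QZ$ with $p^2\varphi=\chi$. The element
$\varphi(z)$ has order $p^2N$.

Apply Proposition \ref{tensor} to $\psi=p\varphi$, obtaining $m$ and $c$. Take
$n=m+p-1$, and let $D=R_n^p\gamma_p(R_n)$ and $\mu$ be as in Lemma
\ref{magnus}. The group $\pi_{(n)}/D$ is a finite $p$-group of exponent
dividing $pq$. Regard $\mu$ as a homomorphism on $\wt D$ that vanishes on $z$,
and define a homomorphism
$$
\chi'\colon\wt D\to\QZ,\qquad \chi'(d)=\varphi(d)+\langle c,\mu(d)\rangle .
$$
Then $\chi'(z)=\varphi(z)$, so it suffices to prove that $\chi'$ is invariant.

For $g\in\wt\pi_{(n)}$, the equivariance of $\mu$ gives
$$
(g\chi'-\chi')(d)=(g\varphi-\varphi)(d)+\langle gc-c,\mu(d)\rangle .
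$$
We evaluate this on generators of $\wt D$. On $z$ both terms vanish. On a
commutator $[r_1,\dots,r_p]$ of elements of $\wt R_n$, the first term vanishes
because $g\varphi-\varphi$ is a homomorphism on $\wt R_n$. The second vanishes
by $(i)$, since a symmetric tensor annihilates every Lie bracket. On $r^p$,
with $r\in\wt R_n$, we get
$$
(g\psi-\psi)(r)+\langle gc-c,\bar r^{\otimes p}\rangle
=\langle x(g),\bar r\rangle-\langle x(g),\bar r\rangle=0
$$
by $(ii)$.
\end{proof}

In what follows, $\mathcal H$ is the group of upper unitriangular $3\times3$
matrices over $\Fp$. It is a central extension of $(\Z/p)^2$ by $\Fp$. Two of
its elements commute exactly when their images in $(\Z/p)^2$ are linearly
dependent.

\begin{prop}\label{plain}
Suppose that a marked group of exponent dividing $q$ has a character of level
$N>1$. Then some marked group of exponent dividing $pq$ has an unramified
character of level $pN$.
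\end{prop}

\begin{proof}
Let $G$ and $\chi$ be the given group and character. Choose $n\geq3$ so large
that $pN$ divides the index of every cyclic subgroup of $G_n$. By Lemma
\ref{root} there is $\psi\colon\wt R_n\to\QZ$ with $p\psi=\chi$. Put
$D=R_n^p[R_n,R_n]$, and let $\chi'$ be the restriction of $\psi$ to $\wt D$.
For $g\in G_n$ the homomorphism $g\psi-\psi$ is killed by $p$ and vanishes on
$z$, so it vanishes on $\wt D$. Thus $\chi'$ is a character of level $pN$ of
the group $\pi_{(n)}/D$, whose exponent divides $pq$.

Suppose that $a,b\in\wt\pi_{(n)}$ and $[a,b]\in\wt D$. The images of $a$ and
$b$ generate an abelian subgroup $A$ of $G_n$. Let $L=\pi_1(S_n/A)$ be its
preimage in $\pi_{(n)}$.

We claim that $A$ is cyclic. If not, there is a homomorphism $A\to(\Z/p)^2$
that sends $a,b$ to a basis. Since $n\geq3$ and $A$ has rank $2$, there is a
subgroup $B\leq V_n$ of order $p$ with $A\cap B=1$, and the homomorphism
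extends to $A\times B$. The obstruction to lifting $L\to(\Z/p)^2$ to
$\mathcal H$ lies in $H^2(S_n/A)$. It is pulled back along the covering
$S_n/A\to S_n/(A\times B)$ of degree $p$, so it is zero. A lift
$L\to\mathcal H$ maps $R_n$ to the centre, and hence is trivial on $D$. But
the images of $a$ and $b$ in $\mathcal H$ do not commute, a contradiction.

Since $A$ is cyclic and $\chi$ is invariant, the group $\wt L/\ker\chi$ is
cyclic modulo its centre, and hence abelian. So $\chi$ extends to a
homomorphism $\wt L\to\QZ$. By Lemma \ref{root} and the choice of $n$, this
extension has a $p$th root $\psi'\colon\wt L\to\QZ$ with $\psi'(z)=\psi(z)$.
On $\wt R_n$ the difference $\psi'-\psi$ is killed by $p$ and vanishes on $z$,
so it vanishes on $\wt D$. Therefore $\chi'([a,b])=\psi'([a,b])=0$.
\end{proof}

The tower starts from the following groups. For odd $p$ they are of the type
used by Saltman \cite{Sal} and Bogomolov \cite{Bog} in connection with
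Noether's problem.

\begin{example}\label{start}
Let $X$ have genus two, and put $R=\pi^p\gamma_3(\pi)$. The group $G=\pi/R$
has exponent $p$. It maps onto $H_1(X;\Fp)=\Fp^4$, in whose second homology
$[X]$ is non-zero, so it is marked. Map $\wt\pi$ to $\mathcal H$ by sending
$a_1,b_1$ to generators and $a_2,b_2$ to $1$. Then $\wt R$ goes to the centre
$\Fp$, and $z$ goes to a generator of it. This defines a character $\chi$ of
level $p$.

For odd $p$ this character is unramified. Indeed, the commutator subgroup of
$F/F^p\gamma_3(F)$ is then $\Lambda^2(\Fp^4)$, and $G$ is the quotient of this
group by the central element $w=a_1\wedge b_1+a_2\wedge b_2$. If
$[a,b]\in\wt R$, then $a\wedge b$ is a multiple of $w$. Since $w$ is not
decomposable, $a\wedge b=0$. So the images of $a$ and $b$ in $\mathcal H$
commute.
\end{example}

Recall the numbers $e(p,s)$ from \eqref{eps}.

\begin{theorem}\label{main}
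For every prime $p$ and every $s\geq1$ there is a finite group $G$ of exponent
$p^s$ such that $H_2(G)$ contains an element of order $p^{e(p,s)}$.
\end{theorem}

\begin{proof}
Say that a pair $(s,e)$ occurs if some marked group of exponent dividing $p^s$
has a character of level $p^e$. Mark the pair with a star if the character can
be chosen unramified. For $e\geq1$, Propositions \ref{gain} and \ref{plain}
give the implications
$$
(s,e)^*\Rightarrow(s+1,e+2),\qquad (s,e)\Rightarrow(s+1,e+1)^*.
$$
Starting from Example \ref{start}, we obtain for odd $p$
$$
(1,1)^*\Rightarrow(2,3)\Rightarrow(3,4)^*\Rightarrow(4,6)\Rightarrow(5,7)^*
\Rightarrow\cdots,
$$
and for $p=2$
$$
(1,1)\Rightarrow(2,2)^*\Rightarrow(3,4)\Rightarrow(4,5)^*\Rightarrow(5,7)
\Rightarrow\cdots.
$$
Thus $(s,e(p,s))$ occurs for every $s$, and \eqref{level} gives an element of
the required order. To make the exponent exactly $p^s$, replace $G$ by
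$G\times\Z/p^s$, of which it is a retract.
\end{proof}

\begin{theorem}\label{mainB}
Let $s\geq1$ be odd if $p$ is odd, and even if $p=2$. Then there is a finite
group $G$ of exponent $p^s$ such that $B_0(G)$ contains an element of order
$p^{e(p,s)}$.
\end{theorem}

\begin{proof}
These are the starred pairs of the preceding proof. The class $\alpha$ of an
unramified character lies in $B_0(G)$, and its order is divisible by the
level. Both properties are preserved by inflation to $G\times\Z/p^s$.
\end{proof}

\begin{cor}
For every prime $p$, the ratios $\exp H_2(G)/\exp G$ and
$\exp B_0(G)/\exp G$ are unbounded on finite $p$-groups. Question $(1)$ has a
negative answer in exponent $p^2$ for every odd $p$. Question $(2)$ has a
negative answer in exponent $p^4$ for every odd $p$, and in exponent $32$.
\end{cor}

\begin{cor}
Let $G=F/R$ be a group from Theorem \ref{main}, where $F$ is a free group of
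finite rank. Then each of the following groups contains an element of order
$p^{e(p,s)}$:
\begin{quote}
$(i)$ the quotient $Q(\br,\bff)=\br/(\br\bff+\bff\br)$;

\noindent
$(ii)$ the homotopy group $\pi_3(\Sigma BG)$, and the non-abelian tensor
square $G\otimes G$;

\noindent
$(iii)$ the subgroup $[E,E]\cap Z(E)$ of some finite $p$-group $E$ for which
$E/Z(E)$ has exponent dividing $p^s$.
\end{quote}
\end{cor}

\begin{proof}
The group $Q(\br,\bff)\cong R/[R,F]$ contains $H_2(G)$. By \cite{BL}, the
finite group $\pi_3(\Sigma BG)$ is a subgroup of $G\otimes G$ and maps onto
$H_2(G)$; see also \cite[Remark 3.2]{MPW}. For $(iii)$, take a Schur cover of
$G$.
\end{proof}

\begin{remark}
By Theorem \ref{main}, a bound $\exp H_2(G)\leq c\,(\exp G)^\theta$ for all
finite $p$-groups, with $c$ and $\theta$ depending only on $p$, requires
$\theta\geq3/2$. Our results do not decide Moravec's conjecture that
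$\exp H_2(G)$ divides $(\exp G)^2$, and we do not claim that $3/2$ is optimal.
\end{remark}

\end{document}
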